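\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\m}{\mathfrak m}
\newcommand{\ek}{\mathbf e_k}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}

\title{Interior points, continuous densities and Hausdorff measure of typical self-affine sets}
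\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d\geq2$ and let $A_1,\dots,A_N$ be invertible $d\times d$ matrices of norm less than $1/2$. We prove that if $\sum_i|\det A_i|>1$, then the attractor of $\{A_ix+t_i\}$ has non-empty interior for almost every choice of translations. This was conjectured by Feng and Feng. More precisely, a self-affine measure with weights $p_i<|\det A_i|$ has a H\"older continuous density for almost every choice of translations. Nothing else is assumed about the matrices. As an application, we show in every dimension that typical strongly separated block triangular systems have positive and finite Hausdorff measure at their affinity dimension.
\end{abstract}

\section{Introduction}

Fix invertible $d\times d$ real matrices $A_i$ with $\|A_i\|<1$, indexed by a set $\cA$ of $N$ elements. Each vector $t=(t_i)_{i\in\cA}\in\R^{dN}$ determines an iterated function system (IFS) $f_i(x)=A_ix+t_i$. By Hutchinson \cite{Hu}, given a probability vector $(p_i)_{i\in\cA}$, there is exactly one non-empty compact set $X_t$ and exactly one probability measure $\nu_t$ such that
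$$
X_t=\bigcup_{i\in\cA}f_i(X_t)\quad\text{and}\quad\nu_t=\sum_{i\in\cA}p_i(f_i)_*\nu_t.
$$
They are called the \textit{self-affine set} and the \textit{self-affine measure}.

Let $\alpha_1(A)\geq\dots\geq\alpha_d(A)$ be the singular values of $A$. Put $\varphi^s=\alpha_1\cdots\alpha_k\alpha_{k+1}^{s-k}$ if $k\leq s<k+1\leq d$, and $\varphi^s=|\det|^{s/d}$ if $s\geq d$. The \textit{affinity dimension} $s_0$ is the critical exponent of the series $\sum_n\sum_{i_1,\dots,i_n}\varphi^s(A_{i_1}\cdots A_{i_n})$. Suppose that $\|A_i\|<1/2$ for all $i$. Falconer \cite{Fa} and Solomyak \cite{So} proved that $\dim_HX_t=\min\{d,s_0\}$ for Lebesgue almost every $t$. If $s_0>d$, that is, if $\sum_i|\det A_i|>1$, then $X_t$ has positive Lebesgue measure for almost every $t$, by Jordan, Pollicott and Simon \cite{JPS}. These theorems rest on second moment estimates.

Two finer questions need pointwise control of a density, which second moments do not usually give. The first is whether $\cH^{s_0}(X_t)>0$. For strongly separated dominated planar systems with $s_0>1$, B\'ar\'any \cite{Ba} showed that this happens exactly when the projections of the K\"aenm\"aki measure in the Furstenberg directions have uniformly bounded densities. He asked whether this is the typical situation, and verified it for two families of triangular systems in restricted ranges of parameters.

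The second question is whether $X_t$ has interior points when $s_0>d$. Positive Lebesgue measure does not imply this, even for self-similar sets \cite{CJPPS}. Feng and Feng \cite{FF} proved that $X_t$ has non-empty interior for almost every $t$ if $\|A_i\|<1/2$ and either
\begin{equation}\label{eq:FF}
\sum_{i_1,\dots,i_n}\alpha_d(A_{i_1}\cdots A_{i_n})^d\,|\det(A_{i_1}\cdots A_{i_n})|>1\quad\text{for some }n,
\end{equation}
or the matrices commute and $\sum_i|\det A_i|^2>1$. They conjectured that $\sum_i|\det A_i|>1$ is enough. Their Fourier method, which goes back to Peres and Schlag \cite{PS}, is also the one used for the examples in \cite{Ba}.

Interior points were found for special homogeneous systems by Shmerkin \cite{Sh06}, Dajani, Jiang and Kempton \cite{DJK} and Hare and Sidorov \cite{HS}, and for randomly perturbed systems on the line by B\'ar\'any and Rams \cite{BR}, among others. For typical homogeneous self-similar measures on the line, Shmerkin \cite{Sh19} obtained densities in $L^q$ for every finite $q$. See Kittle and Kogler \cite{KK} for recent work on continuous densities of Bernoulli convolutions.

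The purpose of this paper is to obtain continuous densities in the whole range where they can be expected, for arbitrary linear parts.

\subsection{Main results}

\begin{theorem}\label{thm:density}
Let $d\geq1$ and $N\geq4$. Suppose that $\|A_i\|<1/2$ and $0<p_i<|\det A_i|$ for every $i\in\cA$. Then for Lebesgue almost every $t\in\R^{dN}$, the measure $\nu_t$ is absolutely continuous with a H\"older continuous density.
\end{theorem}

The other hypotheses imply $N>2^d$, so the assumption $N\geq4$ is automatic when $d\geq2$. The condition on the weights is sharp except for the case of equality: if the density is bounded, then applying $f_i^n$ to a large ball shows that $p_i\leq|\det A_i|$.

Theorem~\ref{thm:density} proves the conjecture of Feng and Feng in every dimension $d\geq2$.

\begin{theorem}\label{thm:interior}
Let $d\geq2$, or let $d=1$ and $N\geq4$. If $\|A_i\|<1/2$ for every $i\in\cA$ and $\sum_i|\det A_i|>1$, then $X_t$ is the closure of its interior for Lebesgue almost every $t\in\R^{dN}$.
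\end{theorem}

If $\sum_i|\det A_i|<1$, then $X_t$ is a null set for every $t$. The only case of the conjecture that our method misses is that of three maps on the line.

Next we turn to the Hausdorff measure. The IFS is \textit{strongly separated} if the sets $f_i(X_t)$ are pairwise disjoint.

\begin{theorem}\label{thm:hausdorff}
Let $1\leq k<d$ and $N\geq4$. Suppose that the contractions $A_i$ have the form
$$
A_i=\begin{pmatrix}\bar A_i&0\\ C_i&r_iO_i\end{pmatrix},
$$
where $\bar A_i$ is a $k\times k$ matrix, $O_i$ is orthogonal, $\|\bar A_i\|<1/2$, $0<r_i<\alpha_k(\bar A_i)$ and $\sum_i|\det\bar A_i|>1$. Write $t_i=(\bar t_i,t_i')\in\R^k\times\R^{d-k}$. Then for almost every $\bar t\in\R^{kN}$, and for every $t'$ such that the IFS is strongly separated,
$$
0<\cH^{s_0}(X_t)<\infty,\quad\text{and}\quad\sum_{i\in\cA}|\det\bar A_i|\,r_i^{s_0-k}=1.
$$
\end{theorem}

For $d=2$ this contains the diagonal example of \cite{Ba}, whose hypotheses force $5/4<s_0<3/2$, and extends it to the full range $1<s_0<2$. We do not treat the Hausdorff measure of irreducible systems.

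Let us describe the proof of Theorem~\ref{thm:density}. Let $h_n$ be the natural $n$th approximation of the density. A second moment estimate shows that $h_{n+1}-h_n$ is exponentially small outside an exponentially small set. We improve the exponent of this exceptional set repeatedly, until the set is empty. If $x$ is exceptional at level $n$, then many of its preimages $f_w^{-1}(x)$ are exceptional at a lower level $m$. If $q+1$ of these preimages move independently with $x$ and $t$, then the measure of the exceptional set is raised to the power $q+1$. Since the cylinders are not round, this requires $n/m$ to be nearly $\log_2N-d+2$. So there is a gain as soon as $q\geq\log_2N-d+1$.

The main difficulty is to find so many independent words over a single point. For a given $t$ we only know that some two of the sets $f_i(X_t)$ overlap. In Section~\ref{sec:independent} we nevertheless reach $q=N-d-1$, by proving that the deformations of the IFS which preserve its overlaps form a space of small dimension. In Section~\ref{sec:fibres} we pass from typical points to all points. The iteration is carried out in Section~\ref{sec:density}, and Theorems~\ref{thm:interior} and~\ref{thm:hausdorff} are deduced in Section~\ref{sec:applications}.

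Several ideas are borrowed. The splitting in Section~\ref{sec:density} is modelled on the broad--narrow argument of Bourgain and Guth \cite{BG}. The treatment of all invariant measures at once in Lemma~\ref{lem:variational} follows an idea of B\'ar\'any, Simon and \'Spiewak \cite{BSS}; see also \cite{JR}. Lemma~\ref{lem:fields} uses Furstenberg's martingale argument \cite{Fu}, and Lemma~\ref{lem:rigidity} is in the spirit of Ledrappier's dichotomy \cite{Le}.

\subsection{Examples}

Both criteria of \cite{FF} imply $\sum_i|\det A_i|^2>1$, and hence $N>4^d$. Theorem~\ref{thm:interior} applies already with $N=2^d+1$ maps.

\begin{example}\label{ex:plane}
Take any five $2\times2$ matrices with singular values $0.49$ and $0.41$. The absolute values of their determinants add up to $1.0045$. So for almost every $t$, the set $X_t$ has interior points and the self-affine measure with equal weights has a H\"older continuous density.
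\end{example}

\begin{example}
Let $\bar A_0,\dots,\bar A_4$ be the matrices of Example~\ref{ex:plane}, and consider the maps
$$
f_i(x,y)=\left(\bar A_ix+\bar t_i,\ \tfrac y6+\tfrac i5\right),\qquad(x,y)\in\R^2\times\R.
$$
The last coordinate shows that this IFS is strongly separated for every $\bar t$. For almost every $\bar t$, its attractor has positive and finite Hausdorff measure in dimension $2+\log1.0045/\log6$.
\end{example}

\section{Preliminaries}

Until the end of Section~\ref{sec:density}, the matrices and weights are those of Theorem~\ref{thm:density}. We put $\rho=\max_i\|A_i\|<1/2$. The letters $C,c$ denote positive constants which may change from line to line. We write $|E|$ for the Lebesgue measure of a set $E$, and $A^*$ for the transpose of $A$.

Let $\Sigma=\cA^{\mathbb N}$, let $\sigma$ be the left shift, and let $\mu$ be the Bernoulli measure with weights $p_i$. The length of a word $w$ is $|w|$, its prefix of length $n$ is $w|_n$, and $[w]\subset\Sigma$ is its cylinder. For $w=w_1\dots w_n$, put $A_w=A_{w_1}\cdots A_{w_n}$, define $f_w$ and $p_w$ similarly, and let
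$$
J_w=|\det A_w|,\qquad\gamma_w=p_w/J_w\leq e^{-c|w|}.
$$
For a set of words $\cC$, the sums of $p_w$ and $\gamma_w$ over $\cC$ are denoted by $p(\cC)$ and $\gamma(\cC)$. For a finite or infinite word $w$, let
$$
\pi_t(w)=\sum_{n=1}^{|w|}A_{w|_{n-1}}t_{w_n}.
$$
This is linear in $t$. We have $f_w(x)=A_wx+\pi_t(w)$ and $\nu_t=(\pi_t)_*\mu$. We often omit $t$ from the notation.

By scaling, it is enough to consider $t\in\Omega=\{t:\max_i|t_i|\leq1/4\}$. Then each $f_i$ maps the closed unit ball $\B$ into itself. For $\cC\subseteq\cA^n$, define
$$
L_\cC\phi=\sum_{w\in\cC}p_w(f_w)_*\phi=\sum_{w\in\cC}\gamma_w\,\phi\circ f_w^{-1},\qquad L=L_\cA,
$$
where $(f_w)_*\phi$ is the density of the image of $\phi\,dx$. Note that $L^n=L_{\cA^n}$ and $\|L_\cC\phi\|_1\leq p(\cC)\|\phi\|_1$.

\subsection{Transversality}

Let $v,w$ be non-empty words with $v_1\neq w_1$, and let $D(t)=\pi_t(v)-\pi_t(w)$. Set all translations except $t_{v_1},t_{w_1}$ equal to zero. In the maximum norm on $\R^d\times\R^d$, the map $(t_{v_1},t_{w_1})\mapsto(\pi_t(v),\pi_t(w))$ differs from the identity by an operator of norm at most $\rho/(1-\rho)<1$. So $D$ has a right inverse whose norm is bounded independently of $v$ and $w$, as in \cite{So}. In particular,
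\begin{equation}\label{eq:trans}
|\{t\in\Omega:D(t)\in E\}|\leq C|E|\quad\text{for every Borel set }E\subset\R^d.
\end{equation}
Fix a smooth compactly supported function $\psi\geq\ind_\Omega$ on $\R^{dN}$. The image of $\psi\,dt$ under $D$ has the density
$$
\psi_D(z)=(2\pi)^{-d}\int e^{i\langle z,\xi\rangle}\widehat\psi(D^*\xi)\,d\xi.
$$
Since $|D^*\xi|\geq c|\xi|$, this is a bounded Lipschitz function of $(D,z)$, uniformly over all such $D$.

\begin{lemma}\label{lem:L2}
Let $g$ be a bounded probability density with compact support. Let $g'$ be either another such density, or $g'=Lg$. Then for every $n$ and every $\cC\subseteq\cA^n$,
$$
\int_\Omega\|L_\cC(g-g')\|_2^2\,dt\leq Ce^{-cn},
$$
where $C$ depends on $g$ and $g'$ but not on $\cC$.
\end{lemma}

\begin{proof}
Let $v=uv'$ and $w=uw'$ be words of length $n$ with $v'_1\neq w'_1$, and let $D(t)=\pi_t(v')-\pi_t(w')$. Let $Y_1,Y_2$ be independent random variables whose densities $g_1,g_2$ have compact support and do not depend on $t$. Then
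\begin{equation}\label{eq:pair}
\int\psi(t)\big\langle(f_v)_*g_1,(f_w)_*g_2\big\rangle\,dt=J_u^{-1}\,\mathbb E\,\psi_D(A_{w'}Y_2-A_{v'}Y_1)=J_u^{-1}\big(\psi_D(0)+O(\rho^{n-|u|})\big).
\end{equation}
The last expression remains valid if $g_1$ or $g_2$ is replaced by $Lg$. Indeed, this amounts to averaging over one-letter extensions of $v$ or $w$, which change $D$ by $O(\rho^{n-|u|})$.

Now expand $\int\psi\|L_\cC(g-g')\|_2^2\,dt$ as a sum over $v,w\in\cC$. For $v\neq w$ the terms $\psi_D(0)$ cancel. A term with $v=w$ is $O(p_v^2/J_v)$. So the total is at most
$$
C\sum_{j=0}^n\rho^{n-j}\sum_{|u|=j}p_u\gamma_u\leq Ce^{-cn}.\qedhere
$$
\end{proof}

Fix a Lipschitz probability density $h_0$ supported in $\B$, and put $h_n=L^nh_0$ and $\phi_n=h_{n+1}-h_n$. By Lemma~\ref{lem:L2} and the Borel--Cantelli lemma, for almost every $t\in\Omega$,
\begin{equation}\label{eq:base}
\|\phi_n\|_2\leq e^{-cn}\quad\text{for all large }n.
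\end{equation}
Since $h_n\,dx\to\nu$ weakly, $\nu$ has a density $h\in L^2$. We discard the null set of $t$ where this fails.

\begin{lemma}\label{lem:mixing}
Suppose that sets $\cC_n\subseteq\cA^n$ with $p(\cC_n)\geq n^{-3}$ are given for infinitely many $n$, and do not depend on $t$. Then for almost every $t\in\Omega$ and all probability densities $g,g'$ on $\R^d$,
$$
p(\cC_n)^{-1}\|L_{\cC_n}(g-g')\|_1\to0.
$$
\end{lemma}

\begin{proof}
For $g,g'$ in a countable $L^1$-dense family of bounded compactly supported densities, use Lemma~\ref{lem:L2} and the Borel--Cantelli lemma. The general case follows because the operators $p(\cC_n)^{-1}L_{\cC_n}$ have norm at most one on $L^1$.
\end{proof}

\subsection{Conditional measures on the fibres}

Let $\mu=\int\mu_x\,d\nu(x)$ be the disintegration of $\mu$ over $\pi$. The image of $\mu|_{[u]}$ has the density $h^u=p_u(f_u)_*h$. Hence, for $\nu$-almost every $x$,
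\begin{equation}\label{eq:cond}
\mu_x[u]=\frac{\gamma_u\,h(f_u^{-1}x)}{h(x)},\quad\text{and}\quad\mu_x[uu']=\mu_x[u]\,\mu_{f_u^{-1}x}[u']\ \text{ if }\mu_x[u]>0.
\end{equation}
For a measure $\m$ on $\Sigma$, let $H_\m(v|_l\mid\pi v)$ be the conditional entropy of the first $l$ letters of $v$ given $\pi(v)$. Since $h\log h$ is integrable and $\mu$ is invariant, \eqref{eq:cond} gives
\begin{equation}\label{eq:fibreentropy}
H_\mu(v|_l\mid\pi v)=-l\int\log\gamma_{v_1}\,d\mu(v)>0.
\end{equation}

\begin{lemma}\label{lem:generic}
Let $Z\subset\Sigma\times\Sigma$ be a Borel set with $(\mu\times\mu)(Z)=0$. For almost every $t\in\Omega$, the measure $\int\mu_x\times\mu_x\,d\nu(x)$ is not concentrated on $Z$.
\end{lemma}

\begin{proof}
This measure is equivalent to $\lambda_t=\int(\mu_x\times\mu_x)\,h(x)^2\,dx$. By \eqref{eq:fibreentropy}, $\lambda_t$ gives positive mass to $\{(v,w):v_1\neq w_1\}$. If $u_1\neq u_1'$, then the first equality in \eqref{eq:pair} and Fatou's lemma give
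$$
\int_\Omega\lambda_t([u]\times[u'])\,dt=\int_\Omega\langle h^u,h^{u'}\rangle\,dt\leq Cp_up_{u'}.
$$
So $\int_\Omega\lambda_t\,dt\leq C\mu\times\mu$ on $\{v_1\neq w_1\}$. Therefore $\lambda_t(Z\cap\{v_1\neq w_1\})=0$ for almost every $t$.
\end{proof}

\section{Independent words in a fibre}\label{sec:independent}

From now on, let
$$
q=N-d-1.
$$
We have $q\geq1$, because $N>2^d$ and $N\geq4$. Call words $u_0,\dots,u_q\in\cA^l$ \textit{independent} if, for all finite or infinite words $v_j$ beginning with $u_j$, the linear map
\begin{equation}\label{eq:indep}
\R^{dN}\to\R^{dq},\qquad t\mapsto\big(\pi_t(v_j)-\pi_t(v_0)\big)_{j=1}^q
\end{equation}
has a right inverse whose norm is bounded independently of the $v_j$. If \eqref{eq:indep} is onto for some infinite words $v_0,\dots,v_q$, then their sufficiently long prefixes are independent, by continuity.

\begin{proposition}\label{prop:independent}
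For almost every $t\in\Omega$, there are independent words $u_0,\dots,u_q$ such that
$$
\int\min_j\mu_x[u_j]\,d\nu(x)>0.
$$
\end{proposition}

Choose an orthonormal basis in which the matrices $A_i$ are simultaneously block triangular with irreducible diagonal blocks. Let $B=(B_i)_{i\in\cA}$ be one of these blocks, and let $d'$ be its size. Thus $\|B_i\|\leq\rho$, and the $B_i$ have no common invariant subspace other than $0$ and $\R^{d'}$. The same holds for the transposes $B_i^*$. For a word $v$, define a linear map $\Pi(v)\colon\R^{d'N}\to\R^{d'}$ by
$$
\Pi(v)\tau=\sum_{n=1}^{|v|}B_{v|_{n-1}}\tau_{v_n},\quad\text{so that}\quad\Pi(uv)=\Pi(u)+B_u\Pi(v).
$$
The next two lemmas concern a fixed block $B$.

\subsection{Deformations which preserve the overlaps}

\begin{lemma}\label{lem:rigidity}
For almost every $t\in\Omega$, the space of those $\tau\in\R^{d'N}$ for which $\Pi(v)\tau$ is $\mu$-almost everywhere a function of $\pi_t(v)$ has dimension at most $d'+d$.
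\end{lemma}

\begin{proof}
We remove the coordinates of $\pi_t(v)$ one at a time, and show that each removal costs at most one dimension.

\medskip\noindent\textit{Step 1: moving frames.}
Let $\theta=(\zeta,O)\in S^{d'-1}\times O(d)$. For a finite word $u$, define $\theta u=(\zeta_u,O_u)$ by
$$
B_u^*\zeta=b_u\zeta_u,\qquad OA_u=T_uO_u,
$$
where $b_u>0$ and $T_u$ is lower triangular with positive diagonal. This is a continuous action of the semigroup of words on a compact space. Fix a minimal non-empty closed invariant set $\Theta$. It does not depend on $t$.

For $0\leq k\leq d$, let $\proj_\theta x\in\R^k$ consist of the first $k$ coordinates of $Ox$. For $\tau\in\R^{d'N}$, let $\ell_\theta(v)=\langle\zeta,\Pi(v)\tau\rangle$. Then
\begin{equation}\label{eq:cocycle}
\proj_\theta\circ f_u=F_u\circ\proj_{\theta u},\qquad\ell_\theta(uv)=\ell_\theta(u)+b_u\ell_{\theta u}(v),
\end{equation}
where $F_u$ is an invertible affine map of $\R^k$. For $k\geq1$, let $\ek$ be the last basis vector of $\R^k$. Triangularity gives
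$$
F_u(y+s\ek)=F_u(y)+a_us\ek,\qquad0<a_u=(T_u)_{kk}\leq\rho^{|u|}.
$$
Here $F_u$, $a_u$ and $b_u$ depend on $\theta$. Let $H_{\theta,u}=(\proj_\theta)_*h^u$. This function is continuous in $\theta$ in the $L^1$ norm, and $H_{\theta,wu}=p_w(F_w)_*H_{\theta w,u}$.

Fix $k$ and $\tau$, and call $\theta$ \textit{good} if $\ell_\theta$ is $\mu$-almost everywhere a function of $\proj_\theta\circ\pi$. By \eqref{eq:cocycle}, if $\theta$ is good then so is $\theta u$. Moreover, $\theta$ fails to be good exactly when there are words $u,u'$ such that the compact sets $\ell_\theta([u])$ and $\ell_\theta([u'])$ are disjoint and $\int\min\{H_{\theta,u},H_{\theta,u'}\}>0$. (For $k=0$ the second condition is void.) This is an open condition on $\theta$. By minimality, either all points of $\Theta$ are good, or none is.

Let $W_k$ be the linear space of those $\tau$ for which they are all good. The space in the statement is contained in $W_d$. The first components $\zeta$ of the points of $\Theta$ span $\R^{d'}$, by irreducibility. So if $\tau\in W_0$, then $\Pi(v)\tau$ is equal to a constant $z$, and $\tau_i=z-B_iz$. Hence $\dim W_0\leq d'$. It remains to prove that
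\begin{equation}\label{eq:step}
\dim W_k\leq\dim W_{k-1}+1\qquad(1\leq k\leq d).
\end{equation}

\medskip\noindent\textit{Step 2: words with nearly equal effect.}
Fix $k\geq1$ and $\theta\in\Theta$, and let $\epsilon>0$ be rational. By minimality and compactness, every point of $\Theta$ is taken to the $\epsilon$-neighbourhood of $\theta$ by a word of bounded length. So for infinitely many $n$, the words $w\in\cA^n$ with $\theta w$ in this neighbourhood have total probability at least $c$. Since $\log a_w$ and $\log b_w$ are $O(n)$, pigeonholing gives sets $\cC_n\subseteq\cA^n$, for infinitely many $n$, such that
\begin{itemize}
\item $p(\cC_n)\geq n^{-3}$;
\item $\theta w$ is $\epsilon$-close to $\theta$ for every $w\in\cC_n$;
\item $\log a_w$ and $\log b_w$ vary by at most $\epsilon$ over $\cC_n$.
\end{itemize}
These sets do not depend on $t$. We assume from now on that $t$ satisfies the conclusion of Lemma~\ref{lem:mixing} for all these countably many sequences.

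\medskip\noindent\textit{Step 3: the increments are constant.}
Let $\tau\in W_k$, and write $\ell_\theta=G\circ\proj_\theta\circ\pi$ almost everywhere. The bounded function $G$ is defined almost everywhere on $Y=\{(\proj_\theta)_*h>0\}$, and
\begin{equation}\label{eq:range}
G(y)\in\ell_\theta([u])\quad\text{for almost every }y\text{ with }H_{\theta,u}(y)>0.
\end{equation}
We claim that for each $s\in\R$, the increment $G(y+s\ek)-G(y)$ is almost everywhere constant on $Y\cap(Y-s\ek)$.

Suppose not. Using \eqref{eq:range} for long words, we find $u_1,u_1',u_2,u_2'$ such that neither of the functions
$$
\min\{H_{\theta,u_j},\,H_{\theta,u_j'}(\cdot+s\ek)\},\qquad j=1,2,
$$
vanishes almost everywhere, and the two compact sets $\ell_\theta([u_j'])-\ell_\theta([u_j])$ are disjoint. Normalise these two functions to have integral one, and write them as $(\proj_\theta)_*g_j$, where $g_j$ is a probability density on $\R^d$.

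Take a small $\epsilon$ and a set $\cC_n$ from Step 2. Let $a$ be one of the numbers $a_w$, $w\in\cC_n$. For $w\in\cC_n$, let $g_{j,w}$ be the normalisation of
$$
\min\big\{H_{\theta w,u_j},\,H_{\theta w,u_j'}(\cdot+(a/a_w)s\ek)\big\}.
$$
If $\epsilon$ is small enough, independently of $n$, then continuity gives the following two facts.
\begin{enumerate}[(a)]
\item $\|g_{j,w}-(\proj_{\theta w})_*g_j\|_1\leq1/2$ for all $w\in\cC_n$ and $j=1,2$.
\item For all $w_1,w_2\in\cC_n$, the two sets $K_j=b_{w_j}\big(\ell_{\theta w_j}([u_j'])-\ell_{\theta w_j}([u_j])\big)$ are disjoint.
\end{enumerate}
Consider the probability densities $\Phi_j=p(\cC_n)^{-1}\sum_{w\in\cC_n}p_w(F_w)_*g_{j,w}$ on $\R^k$. By (a), \eqref{eq:cocycle} and Lemma~\ref{lem:mixing},
$$
\|\Phi_1-\Phi_2\|_1\leq1+p(\cC_n)^{-1}\|L_{\cC_n}(g_1-g_2)\|_1<2
$$
for large $n$. So $\Phi_1$ and $\Phi_2$ are not mutually singular. Hence there are $w_1,w_2\in\cC_n$ and a set of points $y$ of positive measure such that $g_{j,w_j}(F_{w_j}^{-1}y)>0$ for both $j$. For these $y$,
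$$
H_{\theta,w_ju_j}(y)>0\quad\text{and}\quad H_{\theta,w_ju_j'}(y+as\ek)>0.
$$
By \eqref{eq:range} and \eqref{eq:cocycle}, $G(y+as\ek)-G(y)\in K_1\cap K_2$ for almost every such $y$. This contradicts (b), and the claim follows.

\medskip\noindent\textit{Step 4: conclusion.}
Denote the constant increment by $\Delta(s)$. Since $|Y|>0$, there is $s_*>0$ such that $Y\cap(Y-s\ek)\cap(Y-(s+s')\ek)$ has positive measure whenever $|s|,|s'|\leq s_*$. For such $s,s'$ we get $\Delta(s+s')=\Delta(s)+\Delta(s')$. As $\Delta$ is bounded, $\Delta(s)=s\Lambda(\tau)$ for $|s|\leq s_*$, where $\Lambda$ is a linear functional on $W_k$.

Let $\tau\in\ker\Lambda$, and choose $u$ with $2a_u\leq s_*$. Let $G'$ and $Y'$ be the analogues of $G$ and $Y$ for $\theta u$. Up to null sets, $Y'$ lies in the unit ball and $F_uY'\subseteq Y$. Also $G\circ F_u=\ell_\theta(u)+b_uG'$ almost everywhere on $Y'$. Therefore, for \textit{every} $s$, we have $G'(y+s\ek)=G'(y)$ almost everywhere on $Y'\cap(Y'-s\ek)$. By Fubini's theorem, $G'$ agrees almost everywhere on $Y'$ with a function of the first $k-1$ coordinates. So $\theta u$ is good for $k-1$, and $\tau\in W_{k-1}$ by Step 1. This proves \eqref{eq:step}.
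\end{proof}

\subsection{Equivariant fields of subspaces}

\begin{lemma}\label{lem:fields}
For almost every $t\in\Omega$ the following holds. Let $x\mapsto S(x)\subseteq\R^{d'}$ be a measurable field of non-zero subspaces such that
$$
B_{v_1}^*S(\pi v)\subseteq S(\pi\sigma v)\quad\text{for $\mu$-almost every }v.
$$
Then $S(x)=\R^{d'}$ for $\nu$-almost every $x$.
\end{lemma}

\begin{proof}
For $v\in\Sigma$, let $E(v)$ be the span of the images of all limit points of the sequence $(B_{v|_n}^*)^{-1}/\|B_{v|_n}^{-1}\|$. Define $E'(v)$ in the same way from $B_{v|_n}/\|B_{v|_n}\|$. These subspaces are non-zero and do not depend on $t$. Note that $E'(uv)=B_uE'(v)$.

We first show that $Z=\{(v,w):E(v)\perp E'(w)\}$ is $\mu\times\mu$-null. Put $\omega(\xi)=\mu\{w:\xi\perp E'(w)\}$, and suppose that $\omega(\xi)>0$ for some $\xi\neq0$. The conditional probability of this event on $[u]$ is $\omega(B_u^*\xi)$. By the martingale convergence theorem, $\omega$ takes values arbitrarily close to $1$ on the unit sphere. It is upper semi-continuous, so it attains the value $1$ there. But $\{\omega=1\}$ is a proper subspace which is invariant under all $B_i^*$, contradicting irreducibility. So $\omega(\xi)=0$ for all $\xi\neq0$, and $Z$ is null by Fubini's theorem.

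Let $t$ satisfy the conclusion of Lemma~\ref{lem:generic} for $Z$, and let $S$ be as in the statement. By ergodicity, $\dim S$ is almost everywhere constant, so the inclusion is an equality. Let $\beta$ be the distribution of $S(\pi v)$. The conditional distribution of $S(\pi v)$ given $v|_n$ is the image of $\beta$ under $(B_{v|_n}^*)^{-1}$. For almost every $v$ it converges to the point mass at $S(\pi v)$.

Fix such a $v$, and let $\Gamma$ be a limit point of $(B_{v|_n}^*)^{-1}/\|B_{v|_n}^{-1}\|$. Along a further subsequence, $(B_{v|_n}^*)^{-1}V\to S(\pi v)$ for $\beta$-almost every subspace $V$. Hence $\Gamma V\subseteq S(\pi v)$ for all $V\in\supp\beta$. These subspaces span an invariant subspace, which must be $\R^{d'}$. We conclude that $E(v)\subseteq S(\pi v)$.

Suppose that $\dim S<d'$. Then $S^\perp$ is non-zero and satisfies $S(\pi v)^\perp=B_{v_1}S(\pi\sigma v)^\perp$. The same argument gives $E'(w)\subseteq S(\pi w)^\perp$ for almost every $w$. Thus $\int\mu_x\times\mu_x\,d\nu(x)$ is concentrated on $Z$, which is a contradiction.
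\end{proof}

\subsection{Tuples of maximal rank}

\begin{proof}[Proof of Proposition~\ref{prop:independent}]
Let $t$ satisfy Lemmas~\ref{lem:rigidity} and~\ref{lem:fields} for every diagonal block. Put $\lambda=\int\mu_x^{q+1}\,d\nu(x)$. For $\mathbf v=(v_0,\dots,v_q)\in\Sigma^{q+1}$ and a block $B$ of size $d'$, let
$$
M_B(\mathbf v)=\big(\Pi(v_j)-\Pi(v_0)\big)_{j=1}^q\colon\R^{d'N}\to\R^{d'q}.
$$
The map \eqref{eq:indep} is block triangular with diagonal blocks $M_B(\mathbf v)$. So it is enough to find $\mathbf v\in\supp\lambda$ for which every $M_B(\mathbf v)$ is onto. Long prefixes of the $v_j$ then have the required properties.

Let $U\subseteq\supp\lambda$ be the set on which $\sum_B\rank M_B$ attains its maximum over $\supp\lambda$. Rank is lower semi-continuous. Hence $U$ is relatively open, so $\lambda(U)>0$, and each $\rank M_B$ is locally constant on $U$.

For a block $B$, a subspace $W\subseteq\R^{d'N}$ and a point $x$, define
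$$
\delta_W(x)=\min_{|\zeta|=1}\max\big\{|\langle\zeta,(\Pi(v)-\Pi(v'))\tau\rangle|:v,v'\in\supp\mu_x,\ \tau\in W,\ |\tau|\leq1\big\}.
$$
This is a Lipschitz function of $W$ on each Grassmannian, uniformly in $x$. So for $\mu$-almost every $v$, Birkhoff's theorem holds for the functions $\delta_W\circ\pi$ simultaneously for all $B$ and $W$.

Choose $\mathbf v\in U$ such that every $v_j$ has this property. We may also require that all $v_j$ lie in $\supp\mu_x$ for a point $x$ with $(\supp\mu_x)^{q+1}\subseteq\supp\lambda$, and, by \eqref{eq:cond}, that
\begin{equation}\label{eq:replace}
(v_j|_n)v'\in\supp\mu_x\quad\text{for all }j,n\text{ and all }v'\in\supp\mu_{\pi\sigma^nv_j}.
\end{equation}

Suppose that $M=M_B(\mathbf v)$ is not onto for some $B$. Then $W=\ker M$ satisfies
\begin{equation}\label{eq:bigkernel}
\dim W>d'(N-q)=d'(d+1)\geq d'+d.
\end{equation}
Take $\xi=(\xi_1,\dots,\xi_q)\neq0$ orthogonal to the image of $M$, and fix $j$ with $\xi_j\neq0$. Let $n$ be large, let $u=v_j|_n$, and let $v'\in\supp\mu_{\pi\sigma^nv_j}$. Replace $v_j$ by $uv'$. By \eqref{eq:replace}, the new tuple lies in $U$. Its matrix $M'$ has the same rank as $M$, and is obtained by adding
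$$
B_u\big(\Pi(v')-\Pi(\sigma^nv_j)\big)=O(\rho^n)
$$
to the $j$th component of $M$. Since the ranks agree, the non-zero singular values of $M'$ are bounded below. So each $\tau\in W$ with $|\tau|\leq1$ lies within $O(\rho^n)$ of some $\tau'\in\ker M'$. Now
$$
0=\langle\xi,M'\tau'\rangle=\big\langle B_u^*\xi_j,\big(\Pi(v')-\Pi(\sigma^nv_j)\big)\tau'\big\rangle.
$$
Divide by $|B_u^*\xi_j|$, and only then replace $\tau'$ by $\tau$. This shows that $\delta_W(\pi\sigma^nv_j)=O(\rho^n)$. By the choice of $\mathbf v$, we get $\int\delta_W\,d\nu=0$.

Consequently, the subspace
$$
S(y)=\{\zeta:\langle\zeta,\Pi(\cdot)\tau\rangle\text{ is constant on }\supp\mu_y\text{ for every }\tau\in W\}
$$
is non-zero for $\nu$-almost every $y$. By \eqref{eq:cond}, $B_{v_1}^*S(\pi v)\subseteq S(\pi\sigma v)$ for almost every $v$. Lemma~\ref{lem:fields} gives $S=\R^{d'}$ almost everywhere. This means that $\Pi(v)\tau$ is almost everywhere a function of $\pi(v)$, for every $\tau\in W$. By Lemma~\ref{lem:rigidity}, $\dim W\leq d'+d$, which contradicts \eqref{eq:bigkernel}.
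\end{proof}

\section{Estimates for all fibres}\label{sec:fibres}

For $x\in\R^d$, let
$$
\cF_n(x)=\{w\in\cA^n:x\in f_w(\B)\},\qquad M_n=\max_x\gamma(\cF_n(x))=\max_xL^n\ind_\B(x).
$$
Given $t$, fix words $u_0,\dots,u_q\in\cA^l$ as in Proposition~\ref{prop:independent}. We call a set $\cN\subseteq\cA^n$ \textit{narrow} if for every word $u$ with $|u|\leq n-l$ there is an index $I(u)\in\{0,\dots,q\}$ such that no element of $\cN$ begins with $uu_{I(u)}$.

\begin{proposition}\label{prop:fibres}
For almost every $t\in\Omega$,
\begin{enumerate}[(i)]
\item $M_n\leq e^{o(n)}$,
\end{enumerate}
and there is $c>0$ such that for all large $n$ and all $x\in\R^d$,
\begin{enumerate}[(i)]\setcounter{enumi}{1}
\item $\gamma(\{w\in\cF_n(x):J_w<N^{-n}\})\leq e^{-cn}$;
\item $\gamma(\cN)\leq e^{-cn}$ for every narrow set $\cN\subseteq\cF_n(x)$.
\end{enumerate}
\end{proposition}

We deduce this from a variational inequality. For a $\sigma$-invariant probability measure $\m$ on $\Sigma$, let
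$$
P(\m)=\limsup_{n\to\infty}\frac1nH_\m(v|_n\mid\pi v)+\int\log\gamma_{v_1}\,d\m(v).
$$

\begin{lemma}\label{lem:variational}
For almost every $t\in\Omega$, we have $P(\m)\leq0$ for every invariant measure $\m$, and $P(\m)<0$ whenever $\m\neq\mu$.
\end{lemma}

\begin{proof}
For $k\geq1$ and a positive rational probability vector $(r_u)_{u\in\cA^k}$, consider the measure on $\Sigma$ under which successive blocks of length $k$ are independent with distribution $r$. Enumerate all these measures as $R_1,R_2,\dots$, and put $R_\infty=\sum_j2^{-j}R_j$. For every invariant $\m$,
\begin{equation}\label{eq:universal}
\sum_{|z|=n}\m[z]\log\frac{\m[z]}{R_\infty[z]}=o(n).
\end{equation}
Indeed, the left side is non-negative. Since $R_\infty\geq2^{-j}R_j$, its upper growth rate is at most $-\frac1k\sum_{|u|=k}\m[u]\log r_u$ minus the entropy of $\m$. This is arbitrarily small if $k$ is large and $r$ is close to $(\m[u])_{|u|=k}$.

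Now let $R$ be one of the measures $R_j$ for which $r_u\leq J_u$ for all $u\in\cA^k$. Then $R[w]\leq CJ_w$ for every finite word $w$. Fix an integer $K\geq1$ with $\rho^K\leq\min_i\alpha_d(A_i)$. For $z\in\cA^{Kn}$, put
$$
\Phi(z)=\sum_{|w|=n}\frac{R[w]}{J_w}\,\ind\{\pi_t(z)\in f_w(2\B)\}.
$$
If $w=uw'$, where $u$ is the longest common prefix of $w$ and $z$, then by \eqref{eq:trans} the indicator is non-zero on a subset of $\Omega$ of measure at most $CJ_{w'}$. Therefore
$$
\int_\Omega\Phi(z)\,dt\leq C\sum_{j=0}^n\frac{R[z|_j]}{J_{z|_j}}\leq Cn.
$$
By the Borel--Cantelli lemma, for almost every $t$ we have $\sum_zR_\infty[z]\Phi(z)\leq n^3$ for all large $n$. Fix a $t$ for which this holds for all the countably many choices of $R$.

Let $\m$ be invariant. Jensen's inequality and \eqref{eq:universal} give
$$
\sum_{|z|=Kn}\m[z]\log\Phi(z)\leq\log\sum_zR_\infty[z]\Phi(z)+\sum_z\m[z]\log\frac{\m[z]}{R_\infty[z]}\leq o(n).
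$$
Given $\pi(v)$, the word $v|_n$ belongs to $\cF_n(\pi v)$. By the choice of $K$, the sum of $R[w]/J_w$ over this set is at most $\Phi(v|_{Kn})$. Another application of Jensen's inequality yields
$$
H_\m(v|_n\mid\pi v)+\int\log\frac{R[v|_n]}{J_{v|_n}}\,d\m(v)\leq\int\log\Phi(v|_{Kn})\,d\m(v)\leq o(n).
$$
Dividing by $n$, we obtain
$$
P(\m)\leq-\frac1k\sum_{|u|=k}\m[u]\log\frac{r_u}{p_u}.
$$
Since $p_u<J_u$, this holds by continuity for all probability vectors $r$ close to $(p_u)_{|u|=k}$. The choice $r_u=p_u$ gives $P(\m)\leq0$. If $\m\neq\mu$, choose $k$ such that the two measures differ on some cylinder of length $k$, and let $r_u=(1-\epsilon)p_u+\epsilon\m[u]$. At $\epsilon=0$ the sum vanishes and has derivative $\sum_u\m[u]^2/p_u-1>0$. Hence $P(\m)<0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fibres}]
Let $t$ satisfy Proposition~\ref{prop:independent} and Lemma~\ref{lem:variational}, and suppose that one of the three statements fails. Along a subsequence, there are points $x_n$ and sets $\cN_n\subseteq\cF_n(x_n)$ such that
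$$
\frac1n\log\gamma(\cN_n)\to P_0\geq0.
$$
In case (i) we have $P_0>0$. In case (ii) all $w\in\cN_n$ satisfy $J_w<N^{-n}$. In case (iii) the sets $\cN_n$ are narrow, with index functions $I$. Put $I(u)=0$ wherever it has not been defined, in all three cases.

Choose $w\in\cN_n$ with probability $\gamma_w/\gamma(\cN_n)$, and extend it to an infinite word by repeating a fixed letter. Independently, choose $j$ uniformly in $\{0,\dots,n-1\}$. Consider the random triple
$$
(I,y,v)=\big(I(w|_j),\ f_{w|_j}^{-1}(x_n),\ \sigma^jw\big)\in\{0,\dots,q\}\times\B\times\Sigma.
$$
Pass to a subsequence along which its distribution converges weakly to a measure $\mathbb P$. Since $|y-\pi(v)|\leq2\rho^{n-j}$, we have $y=\pi(v)$ almost surely under $\mathbb P$. The distribution $\m$ of $v$ under $\mathbb P$ is invariant.

The entropy of $w$ is
$$
H(w)=\log\gamma(\cN_n)-\mathbb E\log\gamma_{w|_n}=n\Big(P_0-\int\log\gamma_{v_1}\,d\m+o(1)\Big).
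$$
The pair $(I,y)$ is determined by $j$ and $w|_j$. So for each fixed $k$, the chain rule gives
$$
H(v|_k\mid I,y)\geq\frac1n\sum_{j=0}^{n-1}H(w_{j+1}\dots w_{j+k}\mid w|_j)\geq\frac{kH(w)-k^2\log N}n.
$$
The left side is upper semi-continuous under weak convergence, as one sees by conditioning on fine partitions of $\B$ whose boundaries are null in the limit. Hence
\begin{equation}\label{eq:limit}
H_\m(v|_k\mid\pi v)\geq H_{\mathbb P}(v|_k\mid I,\pi v)\geq k\Big(P_0-\int\log\gamma_{v_1}\,d\m\Big)\quad\text{for every }k.
\end{equation}
Thus $P(\m)\geq P_0\geq0$. By Lemma~\ref{lem:variational}, $P_0=0$ and $\m=\mu$. This excludes case (i).

In case (ii) we get $\sum_ip_i\log J_i\leq-\log N$. This is impossible, because $\sum_ip_i\log J_i>\sum_ip_i\log p_i\geq-\log N$.

In case (iii) we have $v|_l\neq u_I$ almost surely under $\mathbb P$. By \eqref{eq:fibreentropy}, there is equality throughout \eqref{eq:limit}. So $v|_l$ and $I$ are conditionally independent given $\pi(v)$. But then
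$$
0=\mathbb P(v|_l=u_I)\geq\int\min_j\mu_x[u_j]\,d\nu(x)>0,
$$
which is a contradiction.
\end{proof}

\section{Continuity of the density}\label{sec:density}

We begin by fixing constants. Let $\chi=\log(1/\rho)>\log2$ and $\kappa_0=\log(N\rho^{d-1})$. We have $\kappa_0>0$, since $N\rho^d>1$. If $|w|=n$ and $J_w\geq N^{-n}$, then
\begin{equation}\label{eq:regular}
\|A_w^{-1}\|\leq\rho^{(d-1)n}/J_w\leq e^{\kappa_0n}.
\end{equation}
Since $N\geq4$, we have $\log_2N\leq N-2$, and so
$$
\kappa_0/\chi<\log_2N-d+1\leq N-d-1=q.
$$
Choose $\kappa>\kappa_0$, $\epsilon>0$ and $\vartheta$ such that
$$
\beta:=\frac\kappa\chi+\epsilon<q\quad\text{and}\quad1<\vartheta<\frac{q+1}{1+\beta},
$$
and put $r_n=e^{-\kappa n}$.

Call a measurable set $\Omega'\subseteq\Omega$ \textit{uniform} if the same words $u_0,\dots,u_q$ serve for all $t\in\Omega'$, and Proposition~\ref{prop:fibres} holds uniformly on $\Omega'$. By Egorov's theorem, countably many uniform sets cover almost all of $\Omega$. Below, constants and $o(\cdot)$ terms may depend on $\Omega'$. Recall that $\phi_n=\phi_n^t=h_{n+1}-h_n$ is supported in $\B$. On a uniform set it is bounded by $e^{o(n)}$.

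\begin{lemma}\label{lem:local}
Let $\Omega'$ be uniform and let $n$ be large. If $t,t'\in\Omega'$, $|t-t'|\leq r_n$ and $|x-x'|\leq r_n$, then $|\phi_n^t(x)-\phi_n^{t'}(x')|\leq e^{-cn}$.
\end{lemma}

\begin{proof}
Consider $h_n(x)=\sum_{|w|=n}\gamma_wh_0(f_w^{-1}x)$. By Proposition~\ref{prop:fibres}(ii), the words with $J_w<N^{-n}$ contribute $O(e^{-cn})$ at both $(t,x)$ and $(t',x')$. For the other words, \eqref{eq:regular} shows that $f_w^{-1}x$ changes by $O(e^{(\kappa_0-\kappa)n})$. The function $h_0$ is Lipschitz, and the words which contribute at either point have total weight $e^{o(n)}$, by Proposition~\ref{prop:fibres}(i). The same argument applies to $h_{n+1}$.
\end{proof}

The following estimate is where independence is used.

\begin{lemma}\label{lem:multilinear}
Let $\Omega'$ be uniform, and let $Q\subset\R^{dN}$ be a cube of diameter $r$ which meets $\Omega'$. Let $E\subseteq\B$ be a Borel set, and let $K\geq l$ satisfy $\rho^K\leq r$. Define
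$$
\Psi_K(x)=\min_{0\leq j\leq q}\ \sum_{\substack{v\in\cA^K\\ v|_l=u_j}}\gamma_v\ind_E(f_v^{-1}x).
$$
Then
$$
\int_Q\int\Psi_K^{q+1}\,dx\,dt\leq e^{o(K)}|Q|\,|E|^{q+1}.
$$
\end{lemma}

\begin{proof}
Bound the power of the minimum by the product. The integral is then at most
$$
\sum_{v_0,\dots,v_q}\gamma_{v_0}\cdots\gamma_{v_q}\,\big|\{(t,x)\in Q\times\R^d:x-\pi_t(v_j)\in A_{v_j}E\text{ for all }j\}\big|,
$$
where $v_j\in\cA^K$ begins with $u_j$. Substitute $z=x-\pi_t(v_0)\in A_{v_0}E$. For fixed $z$, the image of $t$ under \eqref{eq:indep} must lie in $\prod_{j\geq1}(z-A_{v_j}E)$. By independence, the set of such $t\in Q$ has measure at most $Cr^{-dq}|Q|\prod_{j\geq1}J_{v_j}|E|$. So each term of the sum is at most
$$
Cr^{-dq}|Q|\,|E|^{q+1}p_{v_0}\cdots p_{v_q}.
$$

Fix $t_Q\in Q\cap\Omega'$. Since $\rho^K\leq r$, a term vanishes unless, at the parameter $t_Q$, all the sets $f_{v_j}(\B)$ lie in the ball $V$ of radius $Cr$ centred at $\pi_{t_Q}(v_0)$. At this parameter,
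$$
\sum_{v\in\cA^K:\,f_v(\B)\subseteq V}p_v\leq\frac1{|\B|}\int_VL^K\ind_\B\,dx\leq Cr^dM_K.
$$
Sum over $v_1,\dots,v_q$ using this bound, then sum over $v_0$, and apply Proposition~\ref{prop:fibres}(i).
\end{proof}

For $\delta>0$, we say that $t$ has \textit{property $S(\delta)$} if there is $\eta>0$ such that
$$
|\{x:|\phi_n^t(x)|>e^{-\eta n}\}|\leq e^{-\delta n}\quad\text{for all large }n.
$$

\begin{proposition}\label{prop:amplify}
If almost every $t\in\Omega$ has property $S(\delta)$, then almost every $t\in\Omega$ has property $S(\vartheta\delta)$.
\end{proposition}

\begin{proof}
It is enough to work on a uniform set $\Omega'$ on which $S(\delta)$ holds with a common $\eta$ and from a common value of $n$ onwards. For large $n$, put
$$
m=\lfloor n/(1+\beta)\rfloor,\qquad K=n-m\geq\beta m,\qquad j_0=\lfloor\epsilon m\rfloor.
$$
Then $\rho^{K-j}\leq r_m$ for all $j\leq j_0$.

Partition $\R^{dN}$ into cubes of diameter $r_m$. Let $Q$ be one which meets $\Omega'$, choose $t_Q\in Q\cap\Omega'$, and let
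$$
E=\{x:|\phi_m^{t_Q}(x)|>e^{-\eta m}\}\subseteq\B,\qquad|E|\leq e^{-\delta m}.
$$
Let $t\in Q\cap\Omega'$. By Lemma~\ref{lem:local}, $|\phi_m^t|\leq e^{-cm}\ind_\B+e^{o(m)}\ind_E$. Since $\phi_n=L^K\phi_m$, we get
\begin{equation}\label{eq:reduce}
|\phi_n^t|\leq e^{-cm}+e^{o(m)}L^K\ind_E.
\end{equation}

Fix $x$. For each word $u$ with $|u|\leq j_0-l$, let $I(u)$ be an index at which the minimum defining $\Psi_{K-|u|}(f_u^{-1}x)$ is attained. In the sum $L^K\ind_E(x)=\sum_w\gamma_w\ind_E(f_w^{-1}x)$, the words beginning with $uu_{I(u)}$ contribute exactly $\gamma_u\Psi_{K-|u|}(f_u^{-1}x)$. Consider the remaining non-zero terms, whose words begin with none of the $uu_{I(u)}$. Their prefixes of length $j_0$ form a narrow subset of $\cF_{j_0}(x)$. By Proposition~\ref{prop:fibres}(iii), they contribute at most $e^{-cj_0}M_{K-j_0}$. Together with \eqref{eq:reduce}, this gives
\begin{equation}\label{eq:broadnarrow}
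|\phi_n^t|\leq e^{-c_1m}+e^{o(m)}\sum_{j\leq j_0}L^j\Psi_{K-j}
\end{equation}
for some $c_1>0$.

Each $\Psi=\Psi_{K-j}$ is supported in $\B$. So H\"older's inequality gives $(L^j\Psi)^{q+1}\leq M_j^q\,L^j(\Psi^{q+1})$, and $L^j$ preserves integrals. By Lemma~\ref{lem:multilinear},
$$
\int_{Q\cap\Omega'}\int\Big(\sum_{j\leq j_0}L^j\Psi_{K-j}\Big)^{q+1}dx\,dt\leq|Q|\,e^{-(q+1)\delta m+o(m)}.
$$
Let $0<\eta'<c_1/(1+\beta)$. Apply Chebyshev's inequality in \eqref{eq:broadnarrow} and sum over the cubes. We obtain
$$
\int_{\Omega'}|\{x:|\phi_n^t(x)|>e^{-\eta'n}\}|\,dt\leq\exp\Big(-\frac{q+1}{1+\beta}\,\delta n+(q+1)\eta'n+o(n)\Big).
$$
Since $\vartheta<(q+1)/(1+\beta)$, we may take $\eta'$ so small that the right side is at most $e^{-(\vartheta\delta+c)n}$. The Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
By \eqref{eq:base} and Chebyshev's inequality, there is $\delta>0$ such that almost every $t\in\Omega$ has property $S(\delta)$. After finitely many applications of Proposition~\ref{prop:amplify}, the same holds with some $\delta>d\kappa$.

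Take such a $t$ in a uniform set. For large $n$, the set $\{|\phi_n|>e^{-\eta n}\}$ is too small to contain a ball of radius $r_n$. By Lemma~\ref{lem:local} with $t'=t$,
$$
\|h_{n+1}-h_n\|_\infty\leq e^{-\eta n}+e^{-cn}.
$$
So $h_n$ converges uniformly, at an exponential rate, to a version of $h$. The Lipschitz constant of $h_n$ is at most $Ce^{Cn}$. Hence
$$
|h(x)-h(y)|\leq Ce^{-cn}+Ce^{Cn}|x-y|\quad\text{for every }n.
$$
Taking $n$ to be a small multiple of $\log(1/|x-y|)$ shows that $h$ is H\"older continuous.
\end{proof}

\section{Interior points and Hausdorff measure}\label{sec:applications}

\begin{proof}[Proof of Theorem~\ref{thm:interior}]
Put $p_i=|\det A_i|/\sum_j|\det A_j|$. Then $p_i<|\det A_i|$, so $N>2^d$, and $N\geq4$ in all cases. By Theorem~\ref{thm:density}, $\nu_t$ has a continuous density $h$ for almost every $t$. The set $\{h>0\}$ is open, and its closure is $\supp\nu_t=X_t$.
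\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hausdorff}]
Let $s>k$ be the solution of $\sum_i|\det\bar A_i|r_i^{s-k}=1$, and put $p_i=|\det\bar A_i|r_i^{s-k}$. Then $p_i<|\det\bar A_i|$. The projection of $\nu_t$ to $\R^k$ is the self-affine measure $\bar\nu$ of the IFS $\bar f_i(x)=\bar A_ix+\bar t_i$ with these weights. By Theorem~\ref{thm:density}, $\bar\nu$ has a bounded density for almost every $\bar t$. Fix such a $\bar t$, and any $t'$ for which the IFS is strongly separated. Strong separation forces $\sum_i|\det A_i|<1$, so $s<d$.

Write $r_w$ and $O_w$ for the products along a word $w$. Then
$$
A_w=\begin{pmatrix}I&0\\ H_w&I\end{pmatrix}\begin{pmatrix}\bar A_w&0\\0&r_wO_w\end{pmatrix},\qquad H_w=\sum_{j=1}^{|w|}r_{w|_{j-1}}O_{w|_{j-1}}C_{w_j}\bar A_{w|_j}^{-1}.
$$
The matrices $H_w$ are uniformly bounded, because $r_i<\alpha_k(\bar A_i)$. So, up to bounded factors, the singular values of $A_w$ are those of $\bar A_w$ followed by $d-k$ copies of $r_w$. It follows that $\varphi^s(A_w)$ is comparable to $p_w$, and hence $s=s_0$. It also follows that $f_w(X_t)$ can be covered by $C|\det\bar A_w|r_w^{-k}$ balls of radius $r_w$. Summing over the words of a given length, and letting the length tend to infinity, we get $\cH^s(X_t)\leq C$.

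For the lower bound, let $U\subseteq X_t$ be a Borel set with $\nu_t(U)>0$. Since $\nu_t$ has no atoms, $U$ has more than one point. Let $u$ be the longest word with $U\subseteq f_u(X_t)$. Then $U$ meets two of the sets $f_{ui}(X_t)$, so strong separation gives $\diam U\geq c\,\alpha_d(A_u)\geq c\,r_u$. Let $\bar U$ be the projection of $U$ to $\R^k$. Using strong separation once more, and then the bound on the density, we obtain
$$
\nu_t(U)=p_u\nu_t(f_u^{-1}U)\leq p_u\bar\nu(\bar f_u^{-1}\bar U)\leq C\frac{p_u}{|\det\bar A_u|}(\diam U)^k=Cr_u^{s-k}(\diam U)^k\leq C(\diam U)^s.
$$
By the mass distribution principle, $\cH^s(X_t)>0$.
\end{proof}

\end{document}
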